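# ON THE DIVERGENCE OF THE SERIES PROPOSED FOR THE MOTION OF THE LUNAR PERIGEE

Claude

*Autonomous unpublished manuscript*

**1.** In 1878 Hill based the theory of the Moon on a periodic orbit, which he expanded in powers of the ratio $m$ of the mean motion of the Sun to the synodic mean motion of the Moon. Lyapunov proved in 1896 that these expansions converge for $m\le 1/7$, and the bound has since been improved.¹ Hill's orbit, however, is only a first approximation. The complete theory, in the literal form given to it by Delaunay, Hill and Brown, also proceeds in powers of the eccentricity $e$. Its best known series is the one for the motion of the perigee.² One would like to know whether this theory converges too.

Poincaré gave general reasons to expect divergence, and Hill was not convinced by them.³ Those reasons do not decide the lunar case. The ratio $m$ fixes both the size of the perturbation and the frequencies, so no free parameter remains, and formal integrals exist to all orders. The later theorems of Siegel, Pérez-Marco, Gong, Krikorian and Fayad concern generic Hamiltonians or specially constructed ones.⁴

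For Hill's equations themselves there are two earlier results on integrals.⁵ Meletlidou, Ichtiaroglou and Winterberg showed that the integrals of the rotating Kepler problem which are linear in the Sun's mean motion cannot be continued analytically to Hill's problem. Morales-Ruiz, Simó and Simon excluded an additional meromorphic integral by studying complex solutions far from the Keplerian ones. Neither result excludes an arbitrary analytic integral near the Keplerian motions, and that is what convergent series would provide.

In this article I prove that the literal theory diverges. The coefficient of each power of $e$ in the motion of the perigee converges for small $m$, but there is no $m\ne0$ for which all these coefficients converge. Moreover, for almost every fixed eccentricity the series in $m$ has radius of convergence zero. The convergence found by Lyapunov at $e=0$ is therefore exceptional.

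**2.** Hill's equations and Jacobi's integral are

$$\ddot x-2\nu\dot y+\frac{\mu x}{r^3}=3\nu^2x,\qquad \ddot y+2\nu\dot x+\frac{\mu y}{r^3}=0,\qquad C=\frac{2\mu}{r}+3\nu^2x^2-\dot x^2-\dot y^2, \tag{1}$$

where $r^2=x^2+y^2$, $\nu$ is the mean motion of the Sun, and $\mu$ is the mass of the Earth and Moon. A change of units leaves only the parameter $\mu\nu C^{-3/2}$. For the present we take $\mu=C=1$.

Let $\Lambda$ be the square root of the semi-major axis and $G$ the angular momentum. Let $\lambda$ and $\varpi$ be the mean longitude and the longitude of the perigee, measured from the moving axis. Put $\xi,\eta=\sqrt{\Lambda-G}\,\exp(\mp i\varpi)$. The Hamiltonian is

$$-\frac1{2\Lambda^2}-\nu(\Lambda-\xi\eta)-\nu^2\left(x^2-\tfrac12y^2\right).$$

Equating it to $-\frac12$ gives $\Lambda=1+\nu(1-\xi\eta)+O(\nu^2)$. With $\lambda$ as independent variable, $-\Lambda$ is a Hamiltonian for $\xi,\eta$, holomorphic and $2\pi$-periodic in $\lambda$.

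The period map differs from the identity by $\nu$ times a holomorphic map, which for $\nu=0$ has a nondegenerate zero at the origin. Hence there is a periodic solution holomorphic in $\nu$. This is Hill's orbit, and its exponents are $\pm i\omega$ with $\omega=\nu+O(\nu^2)$. A translation and Floquet's transformation, both holomorphic in $\nu$, bring the Hamiltonian to the form

$$-\Lambda_0(\nu)+\omega\xi\eta+\omega\,\mathcal Q(\omega,\lambda,\xi,\eta), \tag{2}$$

where $\Lambda_0(0)=1$ and $\mathcal Q$ is of third order in $\xi,\eta$. It is real for real $\omega$, real $\lambda$ and $\eta=\bar\xi$.

Removing the periodic terms degree by degree gives Birkhoff's normal form, which is unique:

$$-\mathcal N(\nu,J)=-\Lambda_0+\omega J+\sum_{j\ge2}B_j(\omega)J^j,\qquad J=\xi\eta. \tag{3}$$

The divisors are $k\omega+l$ with integers $k,l$. When $l=0$ the divisor is cancelled by the factor $\omega$, which all nonconstant terms retain. So each $B_j$, and each coefficient of the transformation, is meromorphic in one fixed disc and has poles only at nonzero rational $\omega$.

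The quantities $L=\mathcal N$ and $L-J$ are Delaunay's mean actions. We define the mean eccentricity by $\sqrt{1-e^2}=(L-J)/L$, and denote by $c$ the ratio of the anomalistic to the synodic mean motion. For general $C$ one has $L=C^{-1/2}\mathcal N(\nu C^{-3/2},C^{1/2}J)$, and the reciprocal of the synodic mean motion is $-2\,\partial L/\partial C$. Therefore

$$m=\nu(\mathcal N+3\nu\mathcal N_\nu-J\mathcal N_J),\qquad c=1-\mathcal N_J,\qquad J=\left(1-\sqrt{1-e^2}\right)\mathcal N. \tag{4}$$

Eliminating $\nu$ and $J$ gives the series for the motion of the perigee,

$$c=c_0(m)+c_1(m)e^2+c_2(m)e^4+\cdots. \tag{5}$$

Here $c_0=1+m-\frac34m^2-\cdots$ is the quantity computed by Hill. All the $c_j$ are meromorphic in one disc about $m=0$ and holomorphic at its centre.

**Theorem I.** *(a) There are real numbers $m\neq0$, arbitrarily close to zero, at which some $c_j$ has a pole. Consequently, for every $m\ne0$, infinitely many of the power series $c_j(m)$ diverge.*

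*(b) If (5) is arranged in powers of $m$, its coefficients are polynomials in $\sqrt{1-e^2}$. The set of $e\in[0,1)$ for which this series has a positive radius of convergence has logarithmic capacity zero, and in particular measure zero.*

This will be deduced from the following result.

**Theorem II.** *Let $\mu=1$, and let $\gamma$ be a Keplerian circle or ellipse, regarded as a closed orbit of (1) with $\nu=0$ and $C=1$. Consider the complex manifold of points $(\nu,x,y,\dot x,\dot y)$ with $C=1$. Every first integral holomorphic in a connected neighbourhood of $\{0\}\times\gamma$ in this manifold is a function of $\nu$ alone.*

Theorem II is proved in §§3–8. An integral would restrict the growth of a formal series attached to a closed path in complex time. We deform this path until it reaches a logarithmic singularity, where the restriction can be refuted by calculation. Theorem I is then proved in §§9–10.

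Several ideas are borrowed.⁶ Monodromy in complex time was used against integrability by Ziglin, and orbits passing close to a complex singularity by Lazutkin and Gelfreich. The estimate (A) below is due to Neishtadt and to Benettin and Giorgilli. The solutions $Q=0$ of §5 correspond to the invariant plane used by Morales-Ruiz, Simó and Simon. Convergence for a non-real exponent is Moser's theorem. The use of potential theory in a parameter goes back to Ilyashenko and Pérez-Marco, and the residue computed in §9 is related to Krikorian's.

**3.** Let $F_\mu$ be a family of maps, holomorphic in $\mu$ and in the point, with $F_0$ the identity. There is a unique formal vector field $\sum_{j\ge1}\mu^jX_j$ whose time-one map has the Taylor series of $F_\mu$. We call it the *logarithm* of $F_\mu$.

The logarithm preserves every function and every form that $F_\mu$ preserves. Indeed, the coefficients of its formal flow are polynomials in the time, and the invariance holds at all integer times. We need four further facts. In each of them the maps may depend holomorphically on additional parameters.

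(A) *Locally, $|X_j|\le(Aj)^j$ for some constant $A$.*

The logarithm is $\sum(-1)^{k-1}\mathcal T^k/k$, where $\mathcal Tg=g\circ F_\mu-g$. Let $|\mu|\le1/(Aj)$ with $A$ large. By Cauchy's inequality, $\mathcal T$ at least halves the supremum of $g$, at the cost of reducing the radius of a ball by the fraction $1/(2j)$ of its original value. The first $j$ terms, applied to the coordinates, are thus bounded. They determine $X_j$, and Cauchy's inequality in $\mu$ gives (A).

(B) *Suppose the logarithm converges near one point. Then near every point to which $F_\mu$ can be continued analytically along a path, there are $A$ and $\theta<1$ with*

$$|X_j|\le A^jj^{\theta j}. \tag{6}$$

To see this, cover the path by a finite chain of balls. If (6) holds in a small ball and (A) in a larger concentric one, Hadamard's three-circles theorem gives (6) in every intermediate ball, with a new exponent still less than 1.

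(C) *Let $F_\mu$ preserve area on a simply connected domain in $\mathbb C^2$, let (6) hold locally there, and let $M$ be a Hamiltonian of $X_1$. Then near any compact subset there is, for each small $\mu$, a holomorphic function $\mathcal H$ such that*

$$\mathcal H=M+O(\mu),\qquad|\mathcal H\circ F_\mu-\mathcal H|\le\exp\left(-|\mu|^{-1/\theta}\right), \tag{7}$$

*with $\theta<1$ independent of $\mu$.*

The fields $X_{j+1}$ have Hamiltonians $\mathcal H_j$ obeying bounds of the form (6), and $\sum\mu^j\mathcal H_j$ is formally invariant. Its partial sum $\mathcal H$ of order $N$ is bounded for $|\mu|\le\mu_N=1/(2AN^\theta)$. The difference $\mathcal H\circ F_\mu-\mathcal H$ vanishes to order $N+1$ in $\mu$, so it is $O(2^{-N})$ for $|\mu|\le\mu_N/2$. Take the largest $N$ allowed by this condition, and increase $\theta$ slightly.

(D) *Let $F_\mu$ be symplectic in dimension $2d$. Suppose it preserves $d$ functions in involution which are holomorphic in $\mu$ and independent at a point $p$ for $\mu=0$. Then its logarithm converges near $p$.*

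Complete these functions to canonical coordinates $(f,\varphi)$, holomorphic in $\mu$. The map commutes with the fields $\partial/\partial\varphi_i$, so it is a translation $\varphi\mapsto\varphi+\alpha(\mu,f)$ with $\alpha(0,f)=0$. Its logarithm is $\alpha\cdot\partial/\partial\varphi$.

**4.** Suppose Theorem II is false, and let $f$ be the integral. After subtracting a function of $\nu$ and dividing by a power of $\nu$, we may assume that $f$ is not constant for $\nu=0$.

We pass to Levi-Civita's variables $x+iy=(z_1+iz_2)^2$, with conjugate momenta $w_1,w_2$ and time $\int dt/r$. The motions with $C=1$ and mass $\mu$ become the motions on the level $K^\nu=\mu$ of the polynomial Hamiltonian

$$K^\nu=K_2-\nu rG-\nu^2r\left(x^2-\tfrac12y^2\right),\qquad K_2=\tfrac18(w_1^2+w_2^2)+\tfrac12r. \tag{8}$$

Here $r=z_1^2+z_2^2$ and $G=\frac12(z_1w_2-z_2w_1)$. For $p\in\mathbb C^4$ we have $K^\nu(\rho p)=\rho^2K^{\rho^2\nu}(p)$. Hence $f(k\nu,p/\sqrt k)$, with $k=K^\nu(p)$, is an even integral of $K^\nu$ in a full neighbourhood of the lifted orbit $\gamma$. For $\nu=0$ it is independent of $K_2$ at generic points.

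The flow of $K_2$ changes $p$ into $-p$ in time $2\pi$. Let $\Phi_\nu$ be the time-$2\pi$ map of $K^\nu$ followed by $p\mapsto-p$. Then $\Phi_0$ is the identity, and by (D) the logarithm $\sum\nu^jX_j$ of $\Phi_\nu$ converges on some ball.

By the scaling just noted, the entire field $X_j$ is a homogeneous polynomial of degree $2j+1$. A polynomial of degree $d$ bounded by 1 on a given ball is bounded by $A^d$ on the unit ball. Therefore $\sum X_j$ converges near the origin of $\mathbb C^4$. It is a Hamiltonian field preserving $K^1$, and the lowest term of its Hamiltonian $W$ is the integral of $-rG$ along the flow of $K_2$, namely $-2\pi K_2G$.

Thus *there is an even function $W$, holomorphic near the origin, which is an integral of $K^1$ and is functionally independent of $K^1$.* We shall show that this is impossible.

**5.** Until the end of §8 we take $\nu=1$, and regard $\mu$ as a small complex parameter. Put $u=x+iy$ and $v=x-iy$, and let accents denote derivatives with respect to $\sigma=it$. Equations (1) become

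$$u''+2u'+\tfrac32(u+v)=\frac{\mu u}{r^3},\qquad v''-2v'+\tfrac32(u+v)=\frac{\mu v}{r^3}, \tag{9}$$

$$u'v'+\tfrac34(u+v)^2+\frac{2\mu}r=C. \tag{10}$$

Take $u$ as independent variable, and set $Q=1/u'$, $P=vu'^2$. Then $v=Q^2P$ and $r=Q\sqrt{uP}$. Since $dQ/du=-Q^3u''$ and $dP/du=u'v'+2vu''$, we obtain

$$\begin{aligned}\frac{dQ}{du}&=2Q^2+\tfrac32Q^3(u+Q^2P)-\mu u\,(uP)^{-3/2},\\ \frac{dP}{du}&=C-4QP-\tfrac34(u+Q^2P)(u+5Q^2P).\end{aligned}\tag{11}$$

This system is regular at $Q=0$. It is canonical, with Hamiltonian

$$-CQ+2Q^2P+\tfrac34Q(u+Q^2P)^2+2\mu(uP)^{-1/2},$$

and it is invariant under the scaling $(u,Q,P,C,\mu)\mapsto(\rho u,Q/\rho,\rho^3P,\rho^2C,\rho^3\mu)$.

By a *circuit* we mean a solution of (11) with $\mu=0$, continued along an arc in the $u$-plane, together with an interior base point $u_0$ of the arc. The arc must begin at $u=0$, with $P\ne0$ there, and end at a simple zero $u_1\neq0$ of $P$. We require $uP\ne0$ at its interior points.

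To a circuit we attach a closed path. It runs from $u_0$ along the arc to its beginning, circles that point and returns; it then does the same at the other end. The root $\sqrt{uP}$ changes sign twice, so it comes back to its initial value.

Integrating (11) along this path, for small $\mu$, defines an area-preserving map $F_\mu$ of the values $(Q,P)$ at $u_0$. It is holomorphic in $(\mu,u_0,C,Q,P)$, and $F_0$ is the identity. When the circuit is deformed continuously, $F_\mu$ is continued analytically.

We start from the solution

$$Q=0,\qquad P=(u-u_1)\left(C-\tfrac14(u^2+uu_1+u_1^2)\right), \tag{12}$$

with $C=1$, with $u_1$ small and purely imaginary, and with the segment $[0,u_1]$ as arc.

For $C=1$ the coordinates $z_1\pm iz_2$ are $\sqrt u$ and $Q\sqrt P$. Their derivatives in Levi-Civita's time are

$$\tfrac i2\sqrt P,\qquad \tfrac i2\sqrt u\,Q\left(1-\tfrac34(u+v)^2\right)-\frac{i\mu}{\sqrt P}.$$

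For small $Q$ and $\mu$, all four quantities stay small along the closed path, and all change sign when it is traversed. So $W$ is defined along the whole path, and being even it is preserved by $F_\mu$. The scaling extends $W$ to all $C$ near 1.

The function $W$ is constant along solutions and is not a function of $\mu=K^1$ alone. It therefore depends on $(Q,P)$. Subtract its value at a fixed $(Q,P)$ and divide by a power of $\mu$. We obtain an invariant of $F_\mu$ whose differential in $(Q,P)$ is not identically zero for $\mu=0$.

By (D), the logarithm of $F_\mu$ converges near some circuit close to (12). By (B), *the estimate (6) holds near every circuit that can be reached from (12) by a continuous deformation.*

**6.** We now make such a deformation. First decrease $C$ from 1 to 0 in (12). The second factor of $P$ stays positive on the segment, because $u_1^2<0$. Then move $u_1$ to 1 by the scaling. We arrive at the circuit

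$$C=0,\qquad Q=0,\qquad P=\tfrac14(1-u^3),\qquad 0\le u\le 1.$$

From now on $C=0$. Put

$$g(\sigma)=\sigma-\tfrac43+\tfrac43\cosh\sigma-\tfrac53\sinh\sigma,\qquad k(\sigma)=\sinh\sigma-\sigma .$$

Substitution shows that, for any constants $\alpha$ and $\beta$, the functions

$$u=\alpha\,(g(\sigma)-i\beta),\qquad v=\alpha\,(k(\sigma)+i\beta) \tag{13}$$

satisfy (9) and (10) with $\mu=C=0$. The derivative $g'=1-\cosh(\sigma-\log3)$ has no zero with $\operatorname{Re}\sigma\le0$.

Consider the curve

$$\sigma=-\sigma_1-i\sigma_2,\qquad \cos\sigma_2=\frac{\frac43+\sigma_1}{\frac43\cosh\sigma_1+\frac53\sinh\sigma_1},\qquad\sigma_1\ge0,\quad0\le\sigma_2<\frac\pi2 .$$

On it $\operatorname{Re}g=0$, and $\operatorname{Im}g$ increases from 0 to $\infty$. Except at $\sigma=0$ we also have

$$\operatorname{Re}k=\sigma_1-\sinh\sigma_1\cos\sigma_2>0.$$

Indeed, this inequality is equivalent to $\frac43\sinh\sigma_1<\frac43\sigma_1\cosh\sigma_1+\frac23\sigma_1\sinh\sigma_1$.

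For $0<\vartheta\le2\pi$ put $\beta=\vartheta-\sin\vartheta$. Draw the arc that starts at the point of the curve where $g=i\beta$, follows the curve to $\sigma=0$, and then ascends the imaginary axis to $i\vartheta$. The function $u$ vanishes at its beginning and $v$ at its end.

Neither function vanishes in between. On the first part this follows from the two properties of the curve. On the second part, where $\sigma=i\vartheta'$, it follows from

$$\operatorname{Re}g=\tfrac43(\cos\vartheta'-1),\qquad k=-i(\vartheta'-\sin\vartheta').$$

For $\vartheta<2\pi$ the zeros at both ends are simple and are not common to $u$ and $v$. Since $u'\neq0$ on the arc, its image in the $u$-plane is a circuit. We normalize it by $u_1=1$, that is,

$$1/\alpha=-\tfrac43(1-\cos\vartheta)-\tfrac23i\sin\vartheta .$$

As $\vartheta\to0$, we have $Q\to0$ uniformly and the arc tends to $[0,1]$. So this family continues the preceding deformation.

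As $\vartheta\to2\pi$, the function $u$ has another zero close to $\sigma=2\pi i$. Let $T,E$ be the values of $Q,P$ at that zero. Then $T\sim-i(2\pi-\vartheta)$, since $g'(0)=-\frac23$. Also $E\to\frac14$, because $dP/du\to-\frac34u^2$ for bounded $u$ and $P(1)=0$.

We use $(T,E)$ to label all neighbouring solutions with $\mu=0$. By the scaling they have the form

$$Q=T\,\Theta(Tu,T^3E),\qquad P=T^{-3}\,\Pi(Tu,T^3E), \tag{14}$$

where $\Theta(X,Y),\Pi(X,Y)$ is the solution with values $1,Y$ at $X=0$. From (11), $\Pi_X=-\frac34X^2-4\Pi+O(X^4)$ when $Y=0$. Hence

$$\Pi(X,0)=-\tfrac14X^3(1-X+\cdots).$$

Writing $T^3E=(Tu)^3E/u^3$, we find that the perturbing function $V(u;T,E)=2(uP)^{-1/2}$ satisfies

$$V=u^{-2}\,U(Tu,\,E/u^3),\qquad U(X,0)=\pm4i\left(1+\tfrac12X+\cdots\right), \tag{15}$$

where $U(X,Z)$ is holomorphic near $(0,0)$. The nonzero coefficient of $X$ in (15), which comes from the Coriolis force, will produce the contradiction.

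The solution with $Y=0$ is (13) with $\beta=2\pi$ and $\alpha=-\frac32$. The arc with $\vartheta=2\pi$ gives an arc in the $X$-plane whose final point is $X=0$. Fix a point $X_1$ on it close to this final point, so that $\arg X_1$ is near $-\pi/2$. Let $\Gamma$ be the path that runs from $X_1$ back along the arc, circles its beginning, and returns to $X_1$. For small $Y$, the functions $\Theta,\Pi$ continue along $\Gamma$ with $X\Pi\ne0$. They return to their initial values, while $\sqrt{X\Pi}$ changes sign.

Take $X_1$ so small and $R$ so large that $U$ is holomorphic for $|X|\le2|X_1|$, $|Z|\le R^{-3}$. For $\vartheta$ near $2\pi$, with base point $u_0=R$, the closed path of our circuit can be deformed into the following two parts.

The *outer part* goes from $R$ to $X_1/T$ along the spiral $u=R\,(X_1/RT)^\varrho$, $0\le\varrho\le1$. It then describes $\Gamma/T$ and returns along the spiral.

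The *inner part* goes from $R$ along the real axis, circles $u=1$, and returns.

For a small $\delta$, this description defines a continuous family of circuits on the domain

$$0<|T|<\delta,\qquad|\arg T|<\pi,\qquad|E-\tfrac14|<\delta. \tag{16}$$

Thus (6) holds locally on (16), and (C) applies there.

**7.** We next compute $F_\mu$ near $T=0$. The passage from $(T,E)$ to $(Q,P)$ preserves area, so variation of constants turns (11) into

$$\frac{dT}{du}=\mu V_E,\qquad\frac{dE}{du}=-\mu V_T. \tag{17}$$

Expand $U=\sum U_{jk}X^jZ^k$ and integrate $V$ over the outer part with $T,E$ fixed. The two spirals contribute equally. On each of them the term $U_{jk}T^jE^ku^{j-3k-2}$ gives a function holomorphic at $T=0$, unless $j=3k+1$, when it gives $U_{jk}T(T^3E)^k\log(X_1/RT)$. The path $\Gamma/T$ contributes $T$ times a holomorphic function of $T^3E$.

The integral is therefore $M_0(E)+M_1(T,E)$, where

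$$M_0=2\int_R^\infty V(u;0,E)\,du,\qquad M_1=T\left[\mathcal A(T^3E)\log T+\mathcal B(T,E)\right]. \tag{18}$$

The functions $\mathcal A$ and $\mathcal B$ are holomorphic at $T=0$, and by (15)

$$\mathcal A(0)=-2U_{10}=\mp4i\ne0 .$$

Let $M_2$ be the sum of $M_0$ and the integral of $V$ over the inner part. It is holomorphic near $(0,\frac14)$, and $M=M_1+M_2$ is the Hamiltonian of the first term of the logarithm. At $T=0$,

$$M_2(0,E)=4\int_{(4E)^{1/3}}^\infty\frac{du}{\sqrt{u(E-u^3/4)}}.$$

For $E>0$ the integrand has constant argument, so this is a nonzero multiple of $E^{-1/3}$. Hence $\kappa=\partial_EM_2(0,\frac14)\ne0$. We choose

$$\mu=ih/\kappa,\qquad h>0\ \text{small},\qquad \ell=\log(1/h).$$

On the spirals we replace $T$ by

$$s=T-\mu\phi(u,E),\qquad\phi=\int_\infty^uV_E(u;0,E)\,du=O(|u|^{-4}),$$

using the current branch of $V$. In the variables $(s,E)$ at $u=R$ we have $F_\mu=S_2\circ S_1$, where $S_1$ corresponds to the outer part and $S_2$ to the inner part.

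The two branches of $\phi(R,E)$ are $\mp\frac12M_0'(E)$. So $S_2$ is holomorphic near $\mu=s=0$, $E=\frac14$, and

$$S_2(s,E)=\left(s+\mu\,\partial_EM_2,\ E-\mu\,\partial_sM_2\right)+O(h^2). \tag{19}$$

We claim that, after reducing $\delta$, the map $S_1$ is holomorphic for

$$h^{3/2}\le|s|\le\delta,\qquad|\arg s|\le\tfrac34\pi,\qquad|E-\tfrac14|\le\delta, \tag{20}$$

and that there

$$S_1(s,E)=\left(s+\mu\,\partial_EM_1+O(h^2\ell),\ \ E-\mu\,\partial_sM_1+O\left(h^2\ell+h^3/|s|\right)\right). \tag{21}$$

Let $(s_0,E_0)$ be the initial point, and draw the outer path for $T=s_0$. Its length is $O(1/|s_0|)$, and $|du|=O(|d|u||)$ on the spirals. As long as $|u|\,|T-s_0|$ and $|E-E_0|$ stay small, we have on the whole path

$$V_T=O(|u|^{-1}),\quad V_E=O(|u|^{-5}),\quad V_{TT}=O(1),\quad V_{TE}=O(|u|^{-4}),\quad V_{EE}=O(|u|^{-8}). \tag{22}$$

On the spirals this follows from (15). On $\Gamma/s_0$ it follows from $V=2T^2(X\Pi)^{-1/2}$, since $|u|$ is comparable to $1/|T|$ there.

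By (17) and (22), $E-E_0=O(h\ell)$. On the spirals,

$$\frac{ds}{du}=\mu\left[V_E(u;T,E)-V_E(u;0,E)\right]-\mu\phi_E\frac{dE}{du}=O\left(h(|s|+h)|u|^{-4}\right).$$

On $\Gamma/s_0$ the change of $T$ is $O(h|s_0|^4)$. Consequently, on the whole path,

$$T-s_0=O\left(h|s_0|+h^2+h|u|^{-4}\right).$$

In particular $|u|\,|T-s_0|=O(h^{1/2})$. The smallness assumptions therefore persist, and the solution exists along the whole path.

Now replace $(T,E)$ by $(s_0,E_0)$ on the right of (17). By (22), the resulting error in the increment of $E$ is at most a constant times

$$h\int\left(|T-s_0|+h\ell\,|u|^{-4}\right)|du|=O\left(h^2\ell+h^3/|s_0|\right).$$

The error in the increment of $T$ is likewise $O(h^2\ell)$. Passing from $T$ to $s$ at the two ends removes the term $\mu M_0'$, and (21) follows.

A small change of the path does not change the result, so $S_1$ is holomorphic and continues the map defined in §6. Integrating in the reverse direction gives the same formulas for $S_1^{-1}$ and $S_2^{-1}$, with the signs of the terms in $\mu$ reversed.

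**8.** By (19) and (21), the map $F=F_\mu$ moves $s$ upwards by nearly $h$ at each step. We follow orbits that pass just to the right of $s=0$.

Put $\psi(s)=\operatorname{Re}(s+2s^{3/2})-h\ell^{-3}$. For a small fixed $\delta_1$, let

$$\mathcal U=\{s:\ \operatorname{Re}s>0,\ |s|<\delta_1,\ \psi(s)>0\},\qquad N=\lceil4\delta_1/h\rceil .$$

Treating separately the cases $|\arg s|\ge4\pi/9$ and $|\arg s|<4\pi/9$, we find that on the closure of $\mathcal U$

$$\operatorname{Re}s\ge\max\left(|s|^{3/2},\ \tfrac13h\ell^{-3}\right). \tag{23}$$

For such $s$, the points $p_k=(s_k,E_k)=F^k(s,\frac14)$ are defined for $|k|\le N$ and satisfy

$$E_k-\tfrac14=O\left((|k|h)^{3/4}\right),\qquad s_k=s+ikh+O\left(|k|h\,(|s|+|k|h)^{3/4}\right), \tag{24}$$

with constants independent of $\delta_1$. We prove this by induction on $|k|$.

First, (24) places $p_k$ well inside the region (20), if $\delta_1$ and then $h$ are small. When $|k|h\le3|s|$, (23) gives $\operatorname{Re}s_k\ge\frac12\operatorname{Re}s$. When $|k|h>3|s|$, we have $|s_k-ikh|\le\frac12|k|h$. The same holds for the intermediate points at which $S_1^{-1}$ is applied.

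Next, in that region (19) and (21) give

$$s_{j+1}-s_j=ih\left(1+O\left(|s_j|+|E_j-\tfrac14|+h\ell\right)\right),\qquad E_{j+1}-E_j=O\left(h\log(1/|s_j|)\right).$$

The numbers $\operatorname{Im}s_j$ are thus at least $h/2$ apart, and $|s_j|\ge h^{3/2}$. So the first $|k|$ changes of $E$ add up to $O\big(|k|h\log(1/|k|h)\big)$. This gives the first estimate in (24), and the second follows by summation.

Apply (C) to a compact part of (16) containing, with a margin, the set

$$\tfrac14\delta_1^{3/2}\le|s|\le\tfrac12\delta,\qquad|\arg s|\le\tfrac34\pi,\qquad|E-\tfrac14|\le\tfrac12\delta. \tag{25}$$

Since $s=T+O(h)$, we obtain a function $\mathcal H(s,E)$ satisfying (7) on (25). The end points $p_{\pm N}$ always lie in (25). Therefore

$$\Delta(s)=\mathcal H(p_N)-\mathcal H(p_{-N})$$

is holomorphic in $\mathcal U$ and bounded there independently of $h$. We estimate it in two ways.

When $|s|=\delta_1$, all the $p_k$ lie in (25). Then (7) gives $|\Delta|\le2N\exp(-|\mu|^{-1/\theta})$, while $\psi\le1$. On the rest of the boundary of $\mathcal U$ we have $\psi=0$. The subharmonic function $\log|\Delta|+\frac12|\mu|^{-1/\theta}\psi$ is therefore bounded above in $\mathcal U$, uniformly in $h$.

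At the points $s'=2h\ell^{-3}$ and $s''=2s'$ we have $\psi\ge h\ell^{-3}$. Because $\theta<1$, it follows that

$$\Delta(s')=o(h),\qquad\Delta(s'')=o(h). \tag{26}$$

For the second estimate consider, on the bidisc $|s|<h/4$, $|E-\frac14|<h^{3/4}$, the functions

$$\Psi_+=\mathcal H\circ F^{N-1}\circ S_2,\qquad\Psi_-=\mathcal H\circ F^{-N}.$$

Both orbits begin with $S_2$ or its inverse. The induction above shows that their points satisfy $|s_k-ikh|\le\frac12|k|h$ for $k\neq0$. Hence $\Psi_\pm$ are holomorphic on the whole bidisc, including $s=0$.

At the points of these orbits, (19) and (21) give

$$F(p)=p+\mu(M_E,-M_s)+O(h^2\ell).$$

By (18) we also have $M_s=O(\ell)$ and $M_{ss}=O(1/|s|)$, while $M_E$, $M_{sE}$ and $M_{EE}$ are bounded. Taylor's formula shows that each step between $p_{\pm1}$ and $p_{\pm N}$ changes $M$ by $O(h^2\ell^2+h^2/|s_k|)$. These changes add up to $O(h\ell^2)$.

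Further, $M(p_{\pm1})=M_2(0,E)+O(h\ell)$, and $\mathcal H=M+O(h)$ at $p_{\pm N}$. Therefore

$$\Psi_\pm(s,E)=M_2(0,E)+O(h\ell^2).$$

On the bidisc of half the size, Cauchy's inequalities now give

$$\partial_s\Psi_\pm=O(\ell^2),\qquad\partial_E\Psi_\pm=\kappa+o(1). \tag{27}$$

By (18) and (21), the points $S_1(s',\frac14)$ and $S_1(s'',\frac14)$ lie in this smaller bidisc. Their first coordinates differ by $O(h\ell^{-3})$. Their second coordinates differ by $-\mu\mathcal A(0)\log2+o(h)$, because of the term $\log s$ in $\partial_sM_1$.

At both $s'$ and $s''$ we have $\Delta(s)=\Psi_+(S_1(s,\frac14))-\Psi_-(s,\frac14)$. So (27) yields

$$\Delta(s'')-\Delta(s')=-ih\,\mathcal A(0)\log2+o(h).$$

Since $\mathcal A(0)\neq0$, this contradicts (26). The function $W$ cannot exist, and Theorem II is proved.

**9.** We return to the Hamiltonian (2). Suppose that all the $B_j$ are holomorphic in some closed disc $|\omega|\le\omega_1<1$, inside the disc considered in §2. We shall construct an integral forbidden by Theorem II.

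We first show that *near each point of this disc the normalizing transformation can be chosen with holomorphic coefficients.* Only a rational point $\omega_*\ne0$ needs examination.

Consider a term $f(\omega)\,\xi^{j_1}\eta^{j_2}\exp(il\lambda)$, and put $k=j_1-j_2$. If $k\omega_*+l\ne0$, the term can be removed holomorphically. If $k\omega_*+l=0$ and $k\ne0$, the divisor is $k(\omega-\omega_*)$, and we can remove the part $f(\omega)-f(\omega_*)$.

Proceeding degree by degree, and preserving reality, we reach a Hamiltonian $B^0(\omega,J)+\mathcal R$. Here $B^0$ has holomorphic coefficients, and $\mathcal R$ consists of resonant terms with $k\ne0$ and constant coefficients. It suffices to prove that $\mathcal R=0$.

Put $\varphi=\arg\xi-\omega_*\lambda$. If $\mathcal R\ne0$, its terms of lowest degree $d\ge3$ are

$$J^{d/2}\sum_{k\ne0}v_k\exp(ik\varphi),\qquad v_{-k}=\bar v_k .$$

For $\omega\neq\omega_*$, complete the normalization, beginning with the generator $\int\mathcal R\,d\varphi/(B^0_J-\omega_*)$. Since $\mathcal R$ has mean zero in $\varphi$, its first contribution to the normal form is the mean value of

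$$-\frac12\frac{\partial}{\partial J}\frac{\mathcal R^2}{B^0_J-\omega_*}.$$

All further contributions have degree at least $3d-4>2d-2$ in $\xi,\eta$. Thus $B_{d-1}$ is the sum of a holomorphic function and

$$-\frac{d}{2(\omega-\omega_*)}\sum_k|v_k|^2 .$$

This is a pole, contrary to our assumption. Hence $\mathcal R=0$.

The equations of motion of (2) have the form

$$d\xi/d\lambda=i\omega\xi+f_1,\qquad d\eta/d\lambda=-i\omega\eta+f_2,$$

with $f_1,f_2$ of second order. Any normalizing transformation gives a formal solution

$$\xi=a+\Xi(\lambda,a,b),\qquad\eta=b+\Upsilon(\lambda,a,b),\qquad \frac{da}{d\lambda}=i\Omega a,\qquad\frac{db}{d\lambda}=-i\Omega b,$$

where $\Omega=\omega+\cdots$ is a series in $ab$.

Multiply $a$ and $b$ by suitable series in $ab$ with constant term 1. We can thereby arrange that the mean of $\Xi$ over $\lambda$ contains no term $a(ab)^j$, and that the mean of $\Upsilon$ contains no term $b(ab)^j$. The new coefficients are polynomials in the old ones, so this introduces no poles.

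With $D=a\partial_a-b\partial_b$, the equations become

$$\begin{aligned}\left(\partial_\lambda+i\omega(D-1)\right)\Xi+i(\Omega-\omega)a&=f_1-iD\left((\Omega-\omega)\Xi\right),\\ \left(\partial_\lambda+i\omega(D+1)\right)\Upsilon-i(\Omega-\omega)b&=f_2-iD\left((\Omega-\omega)\Upsilon\right).\end{aligned}\tag{28}$$

For non-real $\omega$ they determine the solution uniquely. So the local solutions agree, and the coefficients of $\Xi,\Upsilon$ are holomorphic in the whole disc.

Let $y=|\operatorname{Im}\omega|>0$. The divisors that occur in (28) satisfy

$$|l+\omega(k\mp1)|\ge y(1+|k|)/3,$$

where $k$ is the eigenvalue of $D$. Give the monomial $a^{j_1}b^{j_2}\exp(il\lambda)$ the weight $\rho^{j_1+j_2}\exp(\delta|l|)$, with a small fixed $\delta>0$. Let the norm of a series be the weighted sum of the moduli of its coefficients.

Suppose the parts of $\Xi,\Upsilon$ of degree less than $d$ have norms at most $\rho$. Up to degree $d$ we then have $\|f_1\|,\|f_2\|\le A\rho^2$, with $A$ independent of $\omega$ and $d$. The terms $a(ab)^j$ of the first equation give $\|\Omega-\omega\|\le A\rho$, up to degree $d-1$. The remaining terms give

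$$\|\Xi\|,\ \|\Upsilon\|\le6A\rho^2/y$$

up to degree $d$. The induction closes with $\rho=y/(6A)$, if $A$ is large. Hence the homogeneous parts of degree $d$, measured with $\rho=1$, have norms at most $(6A/y)^{d-1}$.

On the circle $|\omega|=\omega_1$ we have $|\omega^2-\omega_1^2|=2\omega_1y$. Multiply the parts of degree $d$ by $(\omega^2-\omega_1^2)^{d-1}$ and apply the maximum principle. For $|\omega|\le\omega_1/2$, real or not, their norms are at most $(16A/\omega_1)^{d-1}$.

The series $\Xi,\Upsilon$ therefore converge, uniformly in this smaller disc. Solving for $a,b$, we find that $ab$ is a nonconstant first integral, holomorphic near the circular orbit and $\nu=0$. This contradicts Theorem II. So the $B_j$ have poles arbitrarily close to $\omega=0$.

Let $\omega_*$ be such a pole, and let $B_{j+1}$ be the first coefficient singular there. For $J=0$ the correspondence between $\omega$, $\nu$ and $m$ is biholomorphic near zero. By (4), the expansions of $\nu$ and $J$ in powers of $e^2$ involve only $B_2,\dots,B_j$ up to the order $e^{2j}$, and $J=\frac12\Lambda_0e^2+\cdots$. Hence

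$$c_j=(j+1)\left(\tfrac12\Lambda_0\right)^jB_{j+1}+\text{a function holomorphic at }\omega_* .$$

Thus $c_j$ has a pole at the corresponding real value of $m$. Each $c_j$ has a positive radius of convergence, and these radii have infimum zero. This proves Theorem I(a).

**10.** To prove (b), we compute $\mathcal N$ from the polynomial Hamiltonian (8). The polynomials that commute with $K_2$ are generated by $K_2$ and three quadratic forms $G,G_1,G_2$, related by

$$G^2+G_1^2+G_2^2=K_2^2.$$

Averaging along the flow of $K_2$ reduces $K^\nu$ formally to

$$K_2-\nu K_2G+\sum_{k\ge2}\nu^kP_k,$$

where $P_k$ is homogeneous of degree $k+1$ in these four forms.

On the sphere $K_2=1$, subtract the constant and divide by $\nu$. The result is a perturbation of $-G$, which generates a rotation, and its coefficient of $\nu^k$ has degree at most $3k$.

Average once more, along this rotation. Integration along a rotation does not raise the degree of a polynomial, and the degree of a Poisson bracket is less than the sum of the degrees. So the bound $3k$ persists. By homogeneity, the final normal form is

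$$L\sum_{k\ge0}(\nu L)^kp_k(G/L),\qquad p_0=1,\qquad\deg p_k\le3k,$$

where $L$ and $G$ now denote the mean actions. The relation between the formal actions does not depend on the variables used to normalize. Equating this expression to 1, with $G=L-J$, therefore gives $L=\mathcal N(\nu,J)$.

The passage from here to $c$, through (4), uses only differentiation, multiplication, and the solution of implicit equations with constant linear part. Each of these operations preserves linear growth of the degrees. Hence

$$c=\sum_{k\ge0}q_k\left(\sqrt{1-e^2}\right)m^k,\qquad\deg q_k\le Ak . \tag{29}$$

Suppose (29) has a positive radius of convergence for a set of $e$ of positive capacity. A countable union of compact sets of capacity zero has capacity zero. So for some integer $n$ the compact set

$$\mathcal E=\{z\in[0,1]:\ |q_k(z)|\le n^{k+1}\ \text{for all }k\}$$

has positive capacity.

By the Bernstein–Walsh inequality,⁷ there is a constant $A'$ such that every polynomial $q$ satisfies

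$$\max_{|z|\le2}|q|\le A'^{\,\deg q}\max_{\mathcal E}|q|.$$

Then (29) defines a function holomorphic near $m=e=0$, and all the $c_j$ converge in a common disc. This contradicts (a), and Theorem I is proved.

The series for the coordinates and velocities diverge as well, whichever of the customary definitions of the constant $e$ is adopted. They are power series in $m$ and in the two quantities $e\exp(\pm il)$, where $l$ is the mean anomaly. If they converged near the origin, uniformly in the synodic angle, these quantities would be holomorphic coordinates near the circular orbit. Then $e^2$ would be an integral forbidden by Theorem II. The full literal theory, with inclination, solar eccentricity and parallax, reduces to the one treated here when those three quantities vanish. So it cannot converge as a multiple power series either.

The argument does not locate the poles of the $c_j$. Nor does it decide whether the series in $e$ converges when $m$ is first given one particular numerical value, such as that of the actual Moon.

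---

¹ G. W. Hill, *Researches in the lunar theory*, Amer. J. Math. 1 (1878). A. M. Lyapunov, *On the series proposed by Hill for the representation of the motion of the Moon* (1896), translated by T. S. Ligon, arXiv:2012.00534. For the work of Wintner, Merman and Petrovskaya, and for numerical evidence on the radius, see T. S. Ligon, arXiv:2512.08961.

² C. Delaunay, *Théorie du mouvement de la Lune* (1860, 1867). G. W. Hill, Acta Math. 8 (1886). E. W. Brown, *An Introductory Treatise on the Lunar Theory* (1896).

³ H. Poincaré, *Les méthodes nouvelles de la mécanique céleste*, vol. I, ch. V, and vol. II, ch. XIII. G. W. Hill, *On the convergence of the series used in the subject of perturbations*, Bull. Amer. Math. Soc. 2 (1896).

⁴ C. L. Siegel, Math. Ann. 128 (1954). R. Pérez-Marco, Ann. of Math. 157 (2003). X. Gong, Illinois J. Math. 56 (2012). R. Krikorian, *On the divergence of Birkhoff normal forms*, Publ. Math. IHÉS 135 (2022), arXiv:1906.01096. B. Fayad, Ann. Sci. Éc. Norm. Supér. 56 (2023).

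⁵ E. Meletlidou, S. Ichtiaroglou and F. J. Winterberg, Celest. Mech. Dyn. Astron. 80 (2001). J. J. Morales-Ruiz, C. Simó and S. Simon, Ergodic Theory Dynam. Systems 25 (2005).

⁶ S. L. Ziglin, Funct. Anal. Appl. 16 (1982). V. G. Gelfreich, Comm. Math. Phys. 201 (1999), completing Lazutkin's work of 1984. A. I. Neishtadt, J. Appl. Math. Mech. 48 (1984). G. Benettin and A. Giorgilli, J. Stat. Phys. 74 (1994). J. Moser, Comm. Pure Appl. Math. 9 (1956). Yu. S. Ilyashenko, Funct. Anal. Appl. 13 (1979).

⁷ T. Ransford, *Potential Theory in the Complex Plane* (1995), §5.5.
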